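\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\lm}[1]{\langle #1\rangle}
\def\dbF{{\mathbb F}}\def\dbN{{\mathbb N}}\def\dbR{{\mathbb R}}
\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}\def\calP{{\mathcal P}}
\def\gra{{\mathfrak a}}\def\grb{{\mathfrak b}}
\def\bfc{{\mathbf c}}\def\bfm{{\mathbf m}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\bfgam{{\boldsymbol\gamma}}
\def\eps{\varepsilon}\def\lam{\lambda}\def\Lam{\Lambda}
\def\kap{\kappa}\def\ome{\omega}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
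\title[Discrete Fourier restriction]{Discrete Fourier restriction via the pigeonhole principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the estimate
$$\int_{[0,1)^k}\biggl|\sum_{|n|\le N}\gra_ne(\alpha_1n+\ldots+\alpha_kn^k)\biggr|^{2s}\d\bfalp
\ll N^{s-k(k+1)/2}\biggl(\sum_{|n|\le N}|\gra_n|^2\biggr)^s$$
for $s>k^2$. This contains Wooley's discrete restriction theorem. The efficient congruencing iteration is replaced by one application of the pigeonhole principle, and the circle method by a descent through arithmetic progressions. A supplementary argument reaches the range $s>k(k+1)/2$ without induction on the degree.
\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to show that discrete restriction estimates for the curve $(n,n^2,\ldots,n^k)$ follow from little more than Parseval's identity and the pigeonhole principle. To describe the problem, fix an integer $k\ge2$ and write
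$$\kap=\tfrac12k(k+1),\qquad \psi(x;\bfalp)=\alpha_1x+\ldots+\alpha_kx^k,\qquad e(z)=e^{2\pi iz}.$$
With a finitely supported complex sequence $\gra=(\gra_n)_{n\in\dbZ}$ we associate
$$f_\gra(\bfalp)=\sum_n\gra_ne(\psi(n;\bfalp))\quad\text{and}\quad
\|\gra\|=\Bigl(\sum_n|\gra_n|^2\Bigr)^{1/2}.$$
We use $\oint$ for integration over $\dbT^k=(\dbR/\dbZ)^k$. Following Bourgain \cite{Bou1993}, one seeks to bound the moments of $f_\gra$ in terms of $\|\gra\|$. Such a bound is a periodic Strichartz inequality, and its dual controls the restriction of Fourier coefficients to the curve. In \S\S2--4 we prove the following.

\begin{theorem}\label{thm1}
Let $k\ge2$, and let $s\ge k^2$ be real. If $N\ge1$ and $\gra$ is supported in $[-N,N]$, then for each $\eps>0$ one has
$$\oint|f_\gra(\bfalp)|^{2s}\d\bfalp\ll_{k,s,\eps}N^{s-\kap+\eps}\|\gra\|^{2s}.$$
When $s>k^2$, the same bound holds with $\eps=0$.
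\end{theorem}

Wooley \cite[Theorem 1.1]{Woo2015} obtained this statement with $k(k+1)$ in place of $k^2$, so both of his assertions are included. His proof is a weighted form of efficient congruencing \cite{Woo2012}, in which a sequence of mixed mean values is estimated, each in terms of the next. An argument of Hughes, described in \cite[\S1]{Woo2015}, instead derives weighted estimates from Vinogradov's mean value theorem, which then carries the difficulty.

The range $s\ge\kap$ was subsequently reached by Bourgain, Demeter and Guth \cite{BDG2016} through decoupling, and by Wooley \cite{Woo2019} through nested efficient congruencing. Heath-Brown \cite{HB2022} has given a simplified account of the unweighted cubic case. For general $k$, the simplest treatment known to us is that of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ2021}. It uses induction on the degree, decoupling for general curves with torsion, and an iteration among asymmetric bilinear decoupling constants. All of these arguments lose a factor $N^\eps$. That factor is removed by the circle method (see \cite[\S7]{Woo2015}, and compare \cite{Bou1993,HH2016}), which calls on a minor arc estimate for Weyl sums and on bounds for complete sums and oscillatory integrals.

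Our proof of Theorem \ref{thm1} has no iteration of mixed mean values, no induction on $k$, and no major or minor arcs. Apart from textbook algebra and analysis, it quotes only Chebyshev's bound for the $n$th prime. The method is not confined to $s\ge k^2$. In \S5, which is not needed for Theorem \ref{thm1}, we use it to recover the sharp range.

\begin{theorem}\label{thm2}
Both conclusions of Theorem \ref{thm1} hold with $\kap$ in place of $k^2$.
\end{theorem}

By H\"older's inequality, this gives a new proof of \cite[Conjecture 1.4]{Woo2015}, and in particular of the main conjecture in Vinogradov's mean value theorem.

Here is the plan. In \S2 we reduce to bounding the measure of a set $E$ on which $k$ subsums of $f_\gra$, over distinct classes modulo a prime $p$, are all large. For $\bfalp\in E$, and $q$ a power of $p$, let $m_q$ count the points of $E$ that differ from $\bfalp$ by a rational vector with denominator $q$. We show in \S3 that, in passing to progressions modulo $q$, one gains a factor $m_q^{s/k}$ and loses a factor $m_{q^k}$. Now $\log m_q/\log q$ lies in $[0,k]$, so it cannot increase appreciably at every step of the sequence $q,q^k,q^{k^2},\ldots$. When $s=k^2$, there is therefore a modulus at which the gain essentially pays for the loss.

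In \S4 we remove the factor $N^\eps$. Given $R$ well-spaced points, one can pass to progressions modulo a suitable prime while keeping the points well-spaced, and this costs nothing, not even a constant. Repeating the step shortens the sum to length $R^{O(1)}$. The loss $N^\eps$ thus becomes $R^\eps$, which is harmless for every higher moment.

Several ingredients are borrowed. The extremal exponent, the conditioning of variables and the moduli $q,q^k,\ldots$ come from \cite{Woo2012,Woo2015}. Lemma \ref{lem2.2} is the dichotomy of Bourgain and Guth \cite{BG2011}, and Lemma \ref{lem3.1} rests on Linnik's lemma \cite{Lin1943}. The reading of congruences as $p$-adic local constancy appears in \cite{CHL2024}, and the study of large value sets at many scales is a theme of Guth's account \cite{Gut2022} of decoupling for the parabola. Lemma \ref{lem4.1} is a standard argument of large sieve type. The choice of a prime from a short list has a counterpart, serving a different purpose, in \cite[Lemma 4.3]{Woo2015}. Further debts are recorded in \S5. We have not found in the literature the combination of Lemmata \ref{lem3.2} and \ref{lem3.3}, the descent of \S4, or the way in which \S5 avoids estimates of lower degree.

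Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $k$, $s$, $\eps$ and parameters chosen in terms of these, but never on $\gra$.

\section{Translation, dilation and the conditioning process}
Fix a real number $s\ge1$. For $X>0$, let $U(X)=U_s(X)$ be the least number such that
$$\oint|f_\gra(\bfalp)|^{2s}\d\bfalp\le U(X)\|\gra\|^{2s}$$
whenever $\gra$ is supported in a closed real interval of length $X$. For such $\gra$, Cauchy's inequality gives
\begin{equation}\label{2.1}
|f_\gra(\bfalp)|\le(X+1)^{1/2}\|\gra\|.
\end{equation}
Thus $1\le U(X)\le(X+1)^s$, and the exponent
$$\lam=\limsup_{X\to\infty}\frac{\log U(X)}{\log X}$$
lies in $[0,s]$. We have $U(X)\ll X^{\lam+\eps}$ for $X\ge1$.

When $q\in\dbN$ and $\xi\in\dbZ$, put
$$f_q(\bfalp;\xi)=\sum_{n\equiv\xi\mmod q}\gra_ne(\psi(n;\bfalp)),\qquad
\rho_q(\xi)=\biggl(\sum_{n\equiv\xi\mmod q}|\gra_n|^2\biggr)^{1/2}.$$
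Let $G_q=q^{-1}\dbZ^k/\dbZ^k$, a subgroup of $\dbT^k$ of order $q^k$. Define a linear map $\Phi=\Phi_{q,\xi}$ on $\dbR^k$ by
\begin{equation}\label{2.2}
\psi(x;\Phi\bfalp)=\psi(qx+\xi;\bfalp)-\psi(\xi;\bfalp),
\end{equation}
so that
\begin{equation}\label{2.3}
|f_q(\bfalp;\xi)|=|f_\grb(\Phi\bfalp)|,\quad\text{where}\quad\grb_n=\gra_{qn+\xi}.
\end{equation}

\begin{lemma}\label{lem2.1}
The map $\Phi_{q,\xi}$ induces an endomorphism of $\dbT^k$ whose kernel $H_q(\xi)$ has order $q^\kap$ and satisfies $G_q\subseteq H_q(\xi)\subseteq G_{q^k}$. The function $|f_q(\,\cdot\,;\xi)|$ is invariant under translation by $H_q(\xi)$. If $\gra$ is supported in an interval of length $X$, then
$$\oint|f_q(\bfalp;\xi)|^{2s}\d\bfalp\le U(X/q)\rho_q(\xi)^{2s}.$$
\end{lemma}

\begin{proof}
Write $\psi(x;\bfalp)=\psi(\xi;\bfalp)+\sum_{j=1}^k\tau_j(x-\xi)^j$, and call the $\tau_j$ the \emph{Taylor coordinates} of $\bfalp$ at $\xi$. They are obtained from $\bfalp$ by a unipotent integer matrix, which preserves Haar measure on $\dbT^k$ and each group $G_Q$. We have $\Phi\bfalp=(q\tau_1,\ldots,q^k\tau_k)$. Hence $\Phi$ preserves Haar measure, and its kernel is given by the conditions $q^j\tau_j\in\dbZ$ $(1\le j\le k)$. All the claims follow from this and (\ref{2.3}).
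\end{proof}

Next fix an integer $r\ge k$ and a prime $p>r$. A \emph{conditioned function} is one of the form
\begin{equation}\label{2.4}
g(\bfalp)=\min_{1\le i\le r}|f_p(\bfalp;\xi_i)|,
\end{equation}
where $\xi_1,\ldots,\xi_r$ are distinct modulo $p$. Let $V(X)$ be the supremum of $\oint g^{2s}$ over all such $\xi_i$, and all $\gra$ with $\|\gra\|=1$ supported in an interval of length $X$.

\begin{lemma}\label{lem2.2}
Suppose that $p^\lam>(2r)^{2s}$. Then there is no $\mu<\lam$ for which $V(X)\ll X^\mu$ as $X\to\infty$.
\end{lemma}

\begin{proof}
Let $\|\gra\|=1$. The $r$th largest of the $p$ numbers $|f_p(\bfalp;\xi)|$ is $\max_gg(\bfalp)$, where $g$ runs over the $\binom pr$ conditioned functions attached to $\gra$. Hence
$$|f_\gra(\bfalp)|\le r\max_\xi|f_p(\bfalp;\xi)|+p\max_gg(\bfalp).$$
Take $2s$th powers, replace the maxima by sums, and integrate. Since $\sum_\xi\rho_p(\xi)^{2s}\le1$, Lemma \ref{lem2.1} gives
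$$U(X)\le(2r)^{2s}U(X/p)+O(V(X)).$$
Suppose that $V(X)\ll X^\mu$ with $\mu<\lam$. Increasing $\mu$ if necessary, we may assume that $p^\mu>(2r)^{2s}$. Apply the last display repeatedly until the argument of $U$ is less than $1$, and sum a geometric series. This gives $U(X)\ll X^\mu$, contrary to the definition of $\lam$.
\end{proof}

\section{The choice of modulus}
In this section we take $r=k$. Let $\gra$ be supported in an interval of length $X$, with $\|\gra\|=1$, and let $g$ be as in (\ref{2.4}). Given $y>0$, put $E=\{\bfalp\in\dbT^k:g(\bfalp)>y\}$, and define
$$m_q(\bfalp)=\card\bigl(E\cap(\bfalp+G_q)\bigr),\qquad
S_q(\bfalp)=\sum_{\xi=1}^q|f_q(\bfalp;\xi)|^2.$$
Our first lemma shows that $S_q$ is large wherever $m_q$ is large.

\begin{lemma}\label{lem3.1}
When $q=p^b$ with $b\in\dbN$, one has $y^{2k}m_q(\bfalp)\le(qS_q(\bfalp))^k$.
\end{lemma}

\begin{proof}
For $\bfgam\in G_q$ we have
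$$\prod_{i=1}^kf_p(\bfalp+\bfgam;\xi_i)
=\sum_\bfz e\bigl(\psi(z_1;\bfgam)+\ldots+\psi(z_k;\bfgam)\bigr)\prod_{i=1}^kf_q(\bfalp;z_i),$$
where $z_i$ runs over the classes modulo $q$ with $z_i\equiv\xi_i\mmod p$. Distinct tuples $\bfz$ give distinct characters of $G_q$. Indeed, if $\bfz$ and $\bfz'$ give the same character, then their first $k$ power sums agree modulo $q$. As $p>k$, Newton's identities give $\prod_j(x-z_j)\equiv\prod_j(x-z_j')\mmod q$. Put $x=z_i$. The factors $z_i-z_j'$ with $j\ne i$ are coprime to $p$, and so $z_i\equiv z_i'\mmod q$. Parseval's identity on $G_q$ now yields
\[
y^{2k}m_q(\bfalp)\le\sum_{\bfgam\in G_q}\prod_{i=1}^k|f_p(\bfalp+\bfgam;\xi_i)|^2
=q^k\sum_\bfz\prod_{i=1}^k|f_q(\bfalp;z_i)|^2\le(qS_q(\bfalp))^k.\qedhere
\]
\end{proof}

The second lemma bounds the mean value of $S_q$ on $E$, at the cost of a factor $m_{q^k}$.

\begin{lemma}\label{lem3.2}
For every $q\in\dbN$, one has
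$$\int_E\frac{S_q(\bfalp)^s}{m_{q^k}(\bfalp)}\d\bfalp\le q^{-\kap}U(X/q).$$
\end{lemma}

\begin{proof}
Let $w$ equal $1/m_{q^k}$ on $E$, and $0$ elsewhere. The sum of $w$ over any coset of $G_{q^k}$ is at most $1$. Its average over any coset of $H_q(\xi)$ is therefore at most $q^{-\kap}$. Since $|f_q(\,\cdot\,;\xi)|$ is constant on the latter cosets, Lemma \ref{lem2.1} gives
$$\oint|f_q(\bfalp;\xi)|^{2s}w(\bfalp)\d\bfalp\le q^{-\kap}U(X/q)\rho_q(\xi)^{2s}.$$
Now apply the triangle inequality in $L^s(w\d\bfalp)$, noting that $\sum_\xi\rho_q(\xi)^2=1$.
\end{proof}

The pigeonhole principle supplies a modulus at which these two bounds fit together.

\begin{lemma}\label{lem3.3}
When $s=k^2$, one has $\lam\le s-\kap$.
\end{lemma}

\begin{proof}
Suppose that $\Lam=\lam-s+\kap$ is positive. Then $\lam\ge\Lam>0$, so we may fix a prime $p>k$ with $p^\lam>(2k)^{2s}$. Fix also an integer $J\ge2k^2/\Lam$. For large $X$, let $q_0$ be the largest power of $p$ not exceeding $X^{1/k^J}$, and put $q_j=q_0^{k^j}$ $(0\le j\le J)$.

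Let $\bfalp\in E$. Since $1\le m_q(\bfalp)\le q^k$, we may write $m_{q_j}(\bfalp)=q_j^{\sigma_j}$ with $0\le\sigma_j\le k$. For some $j<J$ we then have $\sigma_{j+1}\le\sigma_j+k/J$. With $q=q_j$, it follows from this and Lemma \ref{lem3.1} that
$$m_{q^k}(\bfalp)\le q^{k^2/J}m_q(\bfalp)^k\le q^{\Lam/2}y^{-2s}(qS_q(\bfalp))^s.$$
Every $\bfalp\in E$ therefore satisfies
$$y^{2s}\le\sum_{j=0}^{J-1}q_j^{s+\Lam/2}\,\frac{S_{q_j}(\bfalp)^s}{m_{q_j^k}(\bfalp)}.$$
Integrating over $E$ and applying Lemma \ref{lem3.2}, we obtain
$$y^{2s}\mes(E)\le\sum_{j=0}^{J-1}q_j^{s-\kap+\Lam/2}U(X/q_j)
\ll X^{\lam+\eps}q_0^{-\Lam/2}.$$
As $q_0\gg X^{1/k^J}$, the left side is $O(X^{\lam-\delta})$ with $\delta=\Lam/(3k^J)$, uniformly in $y$. By (\ref{2.1}), we conclude that
$$\oint g^{2s}\le1+2s\int_1^{\sqrt{X+1}}y^{2s-1}\mes\{g>y\}\d y\ll X^{\lam-\delta}\log X.$$
This contradicts Lemma \ref{lem2.2}.
\end{proof}

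Taking $X=2N$, we have proved the case $s=k^2$ of Theorem \ref{thm1}.

\section{The descent through progressions}
Throughout this section, we suppose that $u\ge1$ is a fixed exponent for which
\begin{equation}\label{4.1}
U_u(X)\ll X^{u-\kap+\eps}\qquad(X\ge1).
\end{equation}
Our aim is to deduce the corresponding bound, with $\eps=0$, for every larger exponent.

Given a closed interval $I$ of length $X>0$, define a norm on $\dbR^k$ by
$$\|\bfbet\|_I=\max_{x,x'\in I}|\psi(x;\bfbet)-\psi(x';\bfbet)|.$$
We need two properties of this norm. First, by (\ref{2.2}),
\begin{equation}\label{4.2}
\|\Phi_{q,\xi}\bfbet\|_{(I-\xi)/q}=\|\bfbet\|_I.
\end{equation}
This holds equally for real $q>0$ and $\xi$, and $\det\Phi_{q,\xi}=q^\kap$. Comparing $I$ with $[0,1]$, we see that a ball of radius $t$ has volume $c_kt^kX^{-\kap}$, where $c_k>0$ depends only on $k$. Secondly, when $Q\in\dbN$ and $X\ge3kQ$, one has
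\begin{equation}\label{4.3}
\|\bfbet\|_I\ge2\quad\text{for every non-zero }\bfbet\in Q^{-1}\dbZ^k.
\end{equation}
For $I$ contains at least $3kQ$ integers, and on these $\psi(\,\cdot\,;\bfbet)$ takes at least $3Q$ distinct values, all lying in $Q^{-1}\dbZ$.

A finite family $\calA$ of points of $\dbT^k$ is \emph{$I$-spaced} if no difference of two of its members has a representative $\bfbet\in\dbR^k$ with $\|\bfbet\|_I<1$. We write
$$\|f\|_\calA=\Bigl(\sum_{\bfalp\in\calA}|f(\bfalp)|^{2u}\Bigr)^{1/(2u)}.$$
In the next three lemmata, $I$ has length $X\ge3k$, the sequence $\gra$ is supported in $I$, and $\calA$ is an $I$-spaced family of $R\ge1$ points.

\begin{lemma}\label{lem4.1}
One has $\|f_\gra\|_\calA\ll X^{1/2+\eps}\|\gra\|$.
\end{lemma}

\begin{proof}
Let $B=\{\bfbet:\|\bfbet\|_I<1/6\}$, and fix $x_0\in I$. For $n\in I$, the average $\nu_n$ of $e(\psi(n;\bfbet)-\psi(x_0;\bfbet))$ over $\bfbet\in B$ has real part at least $1/2$. Put $\grb_n=\gra_n/\nu_n$ for $n\in I$, and $\grb_n=0$ otherwise. Then $\|\grb\|\le2\|\gra\|$, and
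$$f_\gra(\bfalp)=\frac1{\mes(B)}\int_Bf_\grb(\bfalp+\bfbet)e(-\psi(x_0;\bfbet))\d\bfbet.$$
By (\ref{4.3}), the ball $B$ injects into $\dbT^k$. Its translates by the points of $\calA$ are disjoint. H\"older's inequality and (\ref{4.1}) therefore give
\[
\|f_\gra\|_\calA^{2u}\le\frac1{\mes(B)}\oint|f_\grb(\bfalp)|^{2u}\d\bfalp
\ll X^{u+\eps}\|\gra\|^{2u}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem4.2}
Let $P$ be the $R^2$th prime, and suppose that $X\ge3kP^{2k}$. Then there is a prime $p\le P$ such that, for every $\xi\in\dbZ$, the family $\Phi_{p,\xi}\calA$ is $(I-\xi)/p$-spaced.
\end{lemma}

\begin{proof}
Let $\bfbet\in\dbR^k$ represent the difference of a pair of members of $\calA$. Say that $p$ fails for this pair if $\|\Phi_{p,\xi}\bfbet-\bfm\|_{(I-\xi)/p}<1$ for some $\xi\in\dbZ$ and $\bfm\in\dbZ^k$. In that case, (\ref{4.2}) and Lemma \ref{lem2.1} show that $\bfgam=\Phi_{p,\xi}^{-1}\bfm$ satisfies
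$$\|\bfbet-\bfgam\|_I<1\quad\text{and}\quad\bfgam\in p^{-k}\dbZ^k.$$
Suppose that distinct primes $p,p'\le P$ fail for the same pair, giving points $\bfgam$ and $\bfgam'$. Then $\|\bfgam-\bfgam'\|_I<2$, so (\ref{4.3}) with $Q=(pp')^k$ forces $\bfgam=\bfgam'$. Since $p$ and $p'$ are coprime, this point lies in $\dbZ^k$, contrary to the spacing of $\calA$. Thus each pair excludes at most one of the first $R^2$ primes, and there are fewer than $R^2$ pairs.
\end{proof}

We can now exchange $X^\eps$ for $R^\eps$ in Lemma \ref{lem4.1}.

\begin{lemma}\label{lem4.3}
One has $\|f_\gra\|_\calA\ll R^\eps X^{1/2}\|\gra\|$.
\end{lemma}

\begin{proof}
Fix $R$, and put $Y=3kP^{2k}$. Chebyshev's bound gives $P\ll R^3$. By Lemma \ref{lem4.1}, there is therefore a number $C_R\ll R^\eps$ such that
\begin{equation}\label{4.4}
\|f_\gra\|_\calA\le C_RX^{1/2}\|\gra\|
\end{equation}
for all $I$, $\gra$ and $\calA$ as above with $3k\le X\le Y$. We prove (\ref{4.4}) for all $X\ge3k$, with the same $C_R$, by induction on $\lceil\log_2X\rceil$. If $X>Y$, take $p$ from Lemma \ref{lem4.2}, so that $3k\le X/p\le X/2$. By (\ref{2.3}), the inductive hypothesis applied to the families $\Phi_{p,\xi}\calA$, and Cauchy's inequality,
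\[
\|f_\gra\|_\calA\le\sum_{\xi=1}^p\|f_p(\,\cdot\,;\xi)\|_\calA
\le C_R(X/p)^{1/2}\sum_{\xi=1}^p\rho_p(\xi)\le C_RX^{1/2}\|\gra\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem4.4}
If {\rm(\ref{4.1})} holds and $s>u$, then $U_s(X)\ll X^{s-\kap}$ for $X\ge1$.
\end{lemma}

\begin{proof}
We may assume that $X\ge3k$. Fix $v$ with $u<v<s$. Let $\gra$ be supported in an interval $I$ of length $X$, with $\|\gra\|=1$, and put $E_\eta=\{\bfalp:|f_\gra(\bfalp)|>\eta X^{1/2}\}$ for $\eta>0$. If $E_\eta$ contains an $I$-spaced family of $R$ points, then Lemma \ref{lem4.3} gives $R\eta^{2u}\ll R^{1-u/v}$, whence $R\ll\eta^{-2v}$. The balls of radius $1$ about the points of a maximal such family cover $E_\eta$. Hence $\mes(E_\eta)\ll\eta^{-2v}X^{-\kap}$. By (\ref{2.1}), the set $E_\eta$ is empty for $\eta\ge2$, and so
\[
\oint|f_\gra(\bfalp)|^{2s}\d\bfalp=2sX^s\int_0^2\eta^{2s-1}\mes(E_\eta)\d\eta\ll X^{s-\kap}.\qedhere
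\]
\end{proof}

Lemma \ref{lem3.3} supplies (\ref{4.1}) with $u=k^2$. Lemma \ref{lem4.4}, with $X=2N$, then gives the required bound with $\eps=0$ for every $s>k^2$. The proof of Theorem \ref{thm1} is complete.

\section{The extension to the critical exponent}
In Lemma \ref{lem3.2} we enlarged $H_q(\xi)$ to the whole of $G_{q^k}$. To prove Theorem \ref{thm2}, we take account of the position of this subgroup, one power of $p$ at a time. The resulting argument is a form of the ball inflation of \cite{BDG2016}, where transversality is likewise checked with Wronskians. Working one scale at a time follows Guth \cite{Gut2015}. Lemma \ref{lem5.2} is an inequality of Brascamp--Lieb type in entropy form (compare \cite{CC2009}), and its proof uses an extremal subspace in the spirit of \cite{BCCT2008}.

Take $s=\kap$, and let $r\ge k$ and $p>r$ be as in \S2. Logarithms in this section are to base $p$. Let $g$ be as in (\ref{2.4}), where $\|\gra\|=1$ and $\gra$ is supported in an interval of length $X$. We wish to bound $Z=\oint g^{2s}$, and may assume that $Z>0$. The $f_p(\,\cdot\,;\xi_i)$ are then non-zero trigonometric polynomials, so $g>0$ almost everywhere. Put $\ome=g^{2s}/Z$.

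For a finite subgroup $G$ of $\dbT^k$, let $A_Gh(\bfalp)$ be the average of $h$ over $\bfalp+G$, and write
$$\lm h=\oint\ome\log h,\qquad d(G)=\lm\ome-\lm{A_G\ome}.$$
Call $h$ \emph{admissible} if it is continuous and bounded below by a positive multiple of a positive power of $g$. In that case $\lm h$ is finite and $A_Gh$ is also admissible.

\begin{lemma}\label{lem5.1}
Let $L\subseteq G$ and $L'$ be finite subgroups of $\dbT^k$, and let $h$ be admissible and $L$-invariant. Then
\begin{gather}
\lm h\le\lm{A_Gh}+d(G)-d(L),\label{5.1}\\
0\le d(G)-d(L)\le\log[G:L],\label{5.2}\\
d(L+L')+d(L\cap L')\le d(L)+d(L').\label{5.3}
\end{gather}
\end{lemma}

\begin{proof}
By Jensen's inequality, the left side of (\ref{5.1}) minus the right side is at most the logarithm of
$$\oint\ome\,\frac{h\,A_G\ome}{A_Gh\,A_L\ome}=\oint h\,\frac{A_G\ome}{A_Gh}=\oint A_G\ome=1.$$
Here we averaged first over $L$ and then over $G$. The case $h=1$ gives the lower bound in (\ref{5.2}), and the upper bound follows from $A_L\ome\le[G:L]A_G\ome$. For (\ref{5.3}), apply (\ref{5.1}) to the groups $L\cap L'\subseteq L$, with $h=A_{L'}\ome$.
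\end{proof}

Abbreviate $d(G_{p^t})$ to $d_t$, and $A_{G_{p^t}}$ to $A_t$. Then $d_0=0$ and $0\le d_t-d_{t-1}\le k$. Let $\calP$ be the space of polynomials over $\dbF_p$ of degree less than $k$. Since $p>k$, for each $t\ge1$ the map sending $\bfc/p^t$ to the derivative $\psi'(x;\bfc)$, reduced modulo $p$, identifies $G_{p^t}/G_{p^{t-1}}$ with $\calP$. For $0\le l\le k$, let $W_l(\xi)\subseteq\calP$ consist of the multiples of $(x-\xi)^l$, and let $L_t(l,\xi)$ be its preimage in $G_{p^t}$. Then
\begin{equation}\label{5.4}
L_t(l,\xi)\subseteq G_{p^{t-1}}+H_{p^b}(\zeta)
\quad\text{when}\quad\zeta\equiv\xi\mmod p\ \text{ and }\ t\le(l+1)b.
\end{equation}
Indeed, the Taylor coordinates at $\zeta$ of an element of $L_t(l,\xi)$ satisfy $p^{t-1}\tau_j\in\dbZ$ for $j\le l$, and $p^{jb}\tau_j\in\dbZ$ for $j>l$.

\begin{lemma}\label{lem5.2}
For each $t\ge1$, all but at most $k^2$ classes $\xi$ modulo $p$ satisfy
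$$d_t-d(L_t(l,\xi))\le\frac lk(d_t-d_{t-1})\qquad(0\le l\le k).$$
\end{lemma}

\begin{proof}
For a subspace $W$ of $\calP$ with preimage $\widetilde W$ in $G_{p^t}$, put
$$\phi(W)=d_t-d(\widetilde W)-\frac{k-\dim W}{k}(d_t-d_{t-1}).$$
We must show that $\phi(W_l(\xi))\le0$. We have $\phi(0)=\phi(\calP)=0$, and by (\ref{5.3}),
\begin{equation}\label{5.5}
\phi(W)+\phi(W')\le\phi(W+W')+\phi(W\cap W').
\end{equation}
Choose $W$ to maximise $\phi$, and let $m=\dim W$. If $m=0$ there is nothing to prove. Otherwise take a basis of $W$ consisting of monic polynomials of degrees $e_1<\ldots<e_m$. Its Wronskian has degree less than $k^2$, with leading coefficient $\prod_{i<j}(e_j-e_i)$, which is non-zero in $\dbF_p$.

If $\xi$ is not a root of the Wronskian, then $W\cap W_m(\xi)=0$, and hence $\calP=W\oplus W_m(\xi)$. Thus $W\cap W_l(\xi)=0$ for $l\ge m$, and $W+W_l(\xi)=\calP$ for $l\le m$. With $W'=W_l(\xi)$, one term on the right of (\ref{5.5}) therefore vanishes, and the other is at most $\phi(W)$. It follows that $\phi(W_l(\xi))\le0$.
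\end{proof}

The next lemma takes the place of Lemmata \ref{lem3.1} and \ref{lem3.2}.

\begin{lemma}\label{lem5.3}
For every $b\in\dbN$, one has
$$\log Z\le\log U(X/p^b)+\frac1k\sum_{j=1}^k(jd_b-d_{jb})+\frac{(\kap+1)k^4b}r.$$
\end{lemma}

\begin{proof}
Put $\theta_t(\xi)=k$ if $\xi$ is exceptional for $t$ in Lemma \ref{lem5.2}, and $\theta_t(\xi)=0$ otherwise. By averaging, we may fix $\xi\in\{\xi_1,\ldots,\xi_r\}$ with
$$\Theta:=\sum_{t=1}^{kb}\theta_t(\xi)\le k^4b/r.$$
By Lemmata \ref{lem5.1} and \ref{lem5.2}, every admissible $L_t(l,\xi)$-invariant function $h$ satisfies
\begin{equation}\label{5.6}
\lm h\le\lm{A_th}+\frac lk(d_t-d_{t-1})+\theta_t(\xi).
\end{equation}

For $t\ge1$, let $T_t=\sum_\zeta|f_{p^t}(\,\cdot\,;\zeta)|^2$, summed over the classes $\zeta$ modulo $p^t$ with $\zeta\equiv\xi\mmod p$. Cauchy's inequality gives $T_t\ge p^{1-t}g^2$, so $T_t$ is admissible. When $t\ge2$, Lemma \ref{lem2.1} and (\ref{5.4}) show that each summand of $T_{t-1}$ is $L_t(1,\xi)$-invariant, and orthogonality gives $A_tT_{t-1}=T_t$. Applying (\ref{5.6}) with $l=1$ for $2\le t\le b$, we find that
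\begin{equation}\label{5.7}
\lm{g^2}\le\lm{T_1}\le\lm{T_b}+d_b/k+\Theta.
\end{equation}

Next put
$$F=\sum_\zeta\rho_{p^b}(\zeta)^{2-2s}|f_{p^b}(\,\cdot\,;\zeta)|^{2s},$$
summed over the classes occurring in $T_b$ for which $\rho_{p^b}(\zeta)\ne0$. H\"older's inequality gives $T_b^s\le F$, and Lemma \ref{lem2.1} gives $\oint F\le U(X/p^b)$. When $0\le l<k$ and $lb<t\le(l+1)b$, each summand of $A_{t-1}F$ is $L_t(l,\xi)$-invariant, by (\ref{5.4}). Applying (\ref{5.6}) to $A_{t-1}F$ for $1\le t\le kb$, we obtain
\begin{align}
s\lm{T_b}\le\lm F&\le\lm{A_{kb}F}+\sum_{l=0}^{k-1}\frac lk(d_{(l+1)b}-d_{lb})+\Theta\notag\\
&=\lm{A_{kb}F}+d_{kb}-\frac1k\sum_{j=1}^kd_{jb}+\Theta.\label{5.8}
\end{align}
Finally, Jensen's inequality gives
\begin{equation}\label{5.9}
\lm{A_{kb}F}+d_{kb}-\lm\ome\le\log\oint\ome\,\frac{A_{kb}F}{A_{kb}\ome}
=\log\oint F\le\log U(X/p^b).
\end{equation}
Since $\log Z=s\lm{g^2}-\lm\ome$ and $s=1+2+\ldots+k$, the lemma follows on combining (\ref{5.7}), (\ref{5.8}) and (\ref{5.9}).
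\end{proof}

\begin{proof}[The proof of Theorem \ref{thm2}]
Take $s=\kap$, and suppose that $\lam>0$. Fix integers $J\ge1$ and $r\ge k$ with
$$\kap/J+(\kap+1)k^4/r\le\lam/2,$$
and then a prime $p>r$ with $p^\lam>(2r)^{2s}$. For large $X$, put $b_0=\lfloor k^{-J}\log X\rfloor$.

Given $g$ as above, write $\sigma(b)=d_b/b$, so that $0\le\sigma(b)\le k$. Starting from $b=b_0$, replace $b$ by $jb$ whenever there is a $j\le k$ with $\sigma(jb)<\sigma(b)-k/J$. This can happen at most $J$ times. We arrive at an integer $b$ with $b_0\le b\le k^Jb_0\le\log X$ and
$$jd_b-d_{jb}\le jbk/J\qquad(1\le j\le k).$$
Lemma \ref{lem5.3} now gives
$$Z\le p^{b\lam/2}U(X/p^b)\ll X^{\lam+\eps}p^{-b_0\lam/2}\ll X^{\lam-\lam/(2k^J)+\eps},$$
uniformly in $g$. This contradicts Lemma \ref{lem2.2}. Hence $\lam=0$, which is the case $s=\kap$ of the theorem. The bound with $\eps=0$ for $s>\kap$ follows from Lemma \ref{lem4.4} with $u=\kap$.
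\end{proof}

\end{document}
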